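\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ram}{ram}
\def\phi{\varphi}
\def\epsilon{\varepsilon}

\begin{document}

\title{Cubic, quartic and dihedral fields for almost every prescribed set of ramified primes}
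\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that for almost every squarefree integer $n$, the number of impure cubic fields ramified at exactly the primes dividing $n$ is asymptotic to the product of local masses predicted by Bhargava's heuristic. In particular, almost every squarefree integer is the radical of a cubic discriminant. Over $\FF_q(x)$, with $q$ prime to $6$, the corresponding number is asymptotic to $2^{t-1}$ for almost every ramification locus, where $t$ is its number of places. We then show that the squarefree integers that are the radical of the discriminant of a $G$-extension of $\QQ$ have full logarithmic density when $G$ is dihedral, or $S_4$, or belongs to a larger class of solvable groups. All results are unconditional.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a global field, let $G$ be a finite group, and let $S$ be a finite set of primes of $K$. The problem of prescribed ramification asks whether some $G$-extension of $K$ ramifies at exactly the primes in $S$, and how many do; see \cite{harbater} for a general discussion. For abelian $G$ this is a matter of class field theory, as in the criterion of Gras and Munnier \cite{gras-munnier}. Cubic fields with a given quadratic resolvent are described in \cite{hasse} (using ring class groups) and in \cite{cohen-morra, cohen-thorne} (using Kummer theory). Over a rational function field, Karemaker, Marques and Sijsling \cite[Theorem 4.1, Corollary 4.2]{KMS} decide existence and count the cubic extensions when the purely cubic closure has genus zero. They point out that in higher genus the answer depends on divisibility by $3$ in a Jacobian. This is the general difficulty: the answer involves class groups of intermediate fields, and these vary erratically with $S$.

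There is nevertheless a simple prediction. Bhargava's heuristic \cite{bhargava} gives the expected number of fields as a product of local masses, and it is applied to individual sets $S$ in \cite{roberts, jones-roberts}. For non-abelian $G$, the cases that have been proved concern sums over many $S$. Thus Davenport and Heilbronn \cite{DH} count cubic fields by discriminant, and Shankar and Thorne \cite{shankar-thorne} count them by the product $n$ of the ramified primes, with secondary terms obtained in \cite{secondary}. The latter sum has order $X \log X$. It is dominated by a set of $n$ of density zero, and it does not show that a typical $n$ occurs at all.

In this paper we treat individual sets $S$, apart from a set of exceptions of density zero. To our knowledge, neither the count nor the existence statement below was previously known, even for $G = S_3$.

Firstly, let $N(n)$ be the number of impure cubic fields that ramify at exactly the primes dividing $n$. Theorem~\ref{thm:mass} states that for almost all squarefree $n$ we have
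\begin{equation*}
  N(n) = \frac{1}{3} \prod_{p \mid n} \nu_p + O\big((\log n)^{2/3 + \epsilon}\big), \qquad \nu_2 = 4, \quad \nu_3 = 8, \quad \nu_p = 2 \ \ (p \geq 5).
\end{equation*}
The main term is the one predicted by the mass heuristic. Its typical size is $(\log n)^{\log 2}$, so this is an asymptotic formula because $\log 2 > 2/3$. In particular, almost every squarefree integer is the radical of a cubic discriminant. Discriminants themselves behave differently: by \cite{DH}, at least half of the negative fundamental discriminants belong to no cubic field.

Secondly, Theorem~\ref{thm:ff} gives the analogue over $\FF_q(x)$. For almost every set $S$ of places, the number of impurely cubic extensions with ramification locus $S$ is asymptotic to $2^{|S|-1}$. The purely cubic closures that occur here have unbounded genus.

Thirdly, in Section~\ref{sec:solvable} we prove existence for many other groups. Corollary~\ref{cor:examples} shows that if $G$ is dihedral, or $S_4$, or a solvable transitive group of prime degree and even order, then every squarefree $n$ outside a set of logarithmic density zero is the product of the ramified primes of a $G$-extension of $\QQ$. This follows from Theorem~\ref{thm:ubiq}, by which a suitable form of this property is inherited by split extensions with semisimple abelian kernel.

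The proof of Theorem~\ref{thm:ubiq} uses no bound on class groups. It rests on a dichotomy. Suppose that a quotient of $G$ has been realized with ramification at the primes dividing $d$. If the relevant Selmer group is large, then $d$ itself occurs for $G$. If it is small, then so is its dual, and some multiple of $d$ in any sufficiently large multiplicative cube occurs for $G$. The exceptional set therefore contains no such cube, whereas Section~\ref{sec:recurrence} produces these cubes in every set of positive upper logarithmic density. The method does not reach all solvable groups, and for general $G$ it does not give natural density; see Remark~\ref{rem:limits}.

Sections~\ref{sec:notions} and~\ref{sec:closure} contain preliminaries. The first recalls the Greenberg--Wiles formula. The second deduces from it the number of cubic extensions with a given purely cubic closure, in a form that covers both $\QQ$ and $\FF_q(x)$.

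\section{Fundamental Notions}\label{sec:notions}

Throughout, $K$ is either $\QQ$ or $\FF_q(x)$ with $q$ prime to $6$. We write $\Gamma_K$ for its absolute Galois group and $I_v$ for an inertia group at $v$. Homomorphisms on Galois groups are continuous. Ramification always refers to non-archimedean places, and field extensions are counted up to isomorphism over $K$. The number of prime factors of $n$ is $\omega(n)$.

\begin{definition}
  A property holds for \emph{almost all} squarefree $n$ if it fails for $o(X)$ squarefree integers $1 \leq n \leq X$. The \emph{upper logarithmic density} of a set $\cB$ of positive integers is
  \begin{equation*}
    \limsup_{X \to \infty} \frac{1}{\log X} \sum_{n \in \cB,\ n \leq X} \frac{1}{n}.
  \end{equation*}
  If it vanishes, then $\cB$ has \emph{logarithmic density zero}.
\end{definition}

Let $M$ be a finite $\Gamma_K$-module whose order is invertible in $K$, and let $M^*$ be its Cartier dual. A class in $H^1(K_v, M)$ is \emph{unramified} if it vanishes in $H^1(I_v, M)$. The unramified classes form a subgroup of order $|H^0(K_v, M)|$. If $v \nmid |M|$ and $M$ is unramified at $v$, then the unramified subgroups for $M$ and $M^*$ are exact annihilators under local duality. The local Euler characteristic formula gives
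\begin{equation}\label{eq:euler}
  |H^1(K_v, M)| = |H^0(K_v, M)| \cdot |H^0(K_v, M^*)| \cdot \big[\mathcal{O}_v : |M| \mathcal{O}_v\big]
\end{equation}
for non-archimedean $v$. These facts can be found in \cite[Chapter VII]{NSW}.

\begin{theorem}[Greenberg--Wiles, {\cite[Theorem 8.7.9]{NSW}}]\label{thm:GW}
  For each place $v$ let $L_v$ be a subgroup of $H^1(K_v, M)$, equal to the unramified subgroup for all but finitely many $v$. Let $\Sel \subset H^1(K, M)$ consist of the classes that lie in every $L_v$, and let $\Sel^* \subset H^1(K, M^*)$ consist of those that lie in every annihilator $L_v^{\perp}$. Then both groups are finite, and
  \begin{equation*}
    \frac{|\Sel|}{|\Sel^*|} = \frac{|H^0(K, M)|}{|H^0(K, M^*)|} \prod_v \frac{|L_v|}{|H^0(K_v, M)|}.
  \end{equation*}
\end{theorem}

\section{Cubic Extensions with a Given Closure}\label{sec:closure}

The \emph{resolvent} of a cubic extension of $K$ is the character $\chi : \Gamma_K \to \{\pm 1\}$ cut out by the square root of its discriminant. Let $\chi_{-3}$ be the cyclotomic character modulo $3$, and put $\chi' = \chi \chi_{-3}$. Then $\chi'$ cuts out the purely cubic closure \cite[Lemma 1.9]{KMS}. The extension is \emph{pure}, that is, generated by a cube root, exactly when $\chi' = 1$. Otherwise it is \emph{impure}.

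Put $M = \FF_3(\chi)$, so that $M^* = \FF_3(\chi')$. Since $S_3 = \FF_3 \rtimes \{\pm 1\}$, the cubic extensions with resolvent $\chi$ correspond to the pairs $\pm c$ of non-zero classes in $H^1(K, M)$. A place is totally ramified exactly when $c$ is ramified there. By \eqref{eq:euler} we obtain the following necessary condition.

\begin{lemma}\label{lem:necessary}
  If $v \nmid 3$ is totally ramified in a cubic extension with resolvent $\chi$, then $\chi'$ is unramified at $v$ and $\chi'(v) = 1$.
\end{lemma}

\begin{definition}
  For a cubic extension $F/K$, put $w_F(v) = 2$ if $v$ splits completely in $F$, put $w_F(v) = 1$ if $v$ is inert, and put $w_F(v) = 0$ otherwise. We extend $w_F$ to a multiplicative function supported on squarefree integers (resp.\ reduced effective divisors).
\end{definition}

Let $S$ be a finite set of non-archimedean places. Let $\chi$ be unramified outside $S$, and let $T$ be the set of places in $S$ at which $\chi$ is unramified. If $K = \FF_q(x)$, put $\kappa = 1$. If $K = \QQ$, put $\kappa = \kappa_\infty \kappa_3$, where $\kappa_\infty = 1/3$ for even $\chi$ and $\kappa_\infty = 1$ for odd $\chi$, and where
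\begin{equation*}
  \kappa_3 =
  \begin{cases}
    1 & \text{if } 3 \notin S, \\
    2 & \text{if } 3 \in T, \\
    6 + 3\chi'(3) & \text{if } 3 \in S \setminus T.
  \end{cases}
\end{equation*}
In the last case $\chi'$ is unramified at $3$, so that $\chi'(3) = \pm 1$.

Over $\QQ$ the next result is contained in the formula of Cohen, Morra and Thorne \cite[Theorem 2.5]{cohen-thorne}. We give a proof by duality, in the manner of \cite{alberts-odorney}, that applies to both base fields.

\begin{proposition}\label{prop:count}
  Suppose that $\chi \neq 1$ and $\chi' \neq 1$. Then the number of cubic extensions of $K$ with resolvent $\chi$ that ramify at exactly the places in $S$ equals
  \begin{equation*}
    \frac{\kappa}{2} \prod_{v \in T,\ v \nmid 3} \big(1 + \chi'(v)\big) + O\bigg( \mathbf{1}_{T = \emptyset} + \sum_F \prod_{v \in T,\ v \nmid 3} w_F(v) \bigg).
  \end{equation*}
  Here $F$ runs over the cubic extensions with resolvent $\chi'$ in which no place $v \nmid 3$ is totally ramified, and the implied constant is absolute.
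\end{proposition}

\begin{proof}
  We need half the number of non-zero classes $c$ that are unramified outside $S$ and ramified at every place in $T$. The zero class satisfies these conditions only if $T = \emptyset$, so we may include it.

  For $U \subset T$, let $L_v$ be all of $H^1(K_v, M)$ if $v \in (S \setminus T) \cup U$, and let it be the unramified subgroup at the other non-archimedean places. At a real place $H^1$ vanishes. Apply Theorem~\ref{thm:GW}, and sum over $U$ with the sign $(-1)^{|T \setminus U|}$. Both global $H^0$ vanish, so the number of classes $c$ is
  \begin{equation*}
    \sum_{y \in H^1(K, M^*)} \prod_v f_v(y).
  \end{equation*}
  Here $f_v(y) = |L_v| \, |H^0(K_v, M)|^{-1} \mathbf{1}_{y_v \in L_v^{\perp}}$ for $v \notin T$. For $v \in T$, the factor $f_v(y)$ is the difference of these expressions for the two choices of $L_v$.

  Let $v \nmid 3$ be non-archimedean. If $v \in S \setminus T$, then $\chi$ and $\chi'$ are both ramified at $v$, so both local $H^1$ vanish by \eqref{eq:euler}, and $f_v = 1$. At the other places $f_v(y) = 0$ if $y$ is ramified at $v$. For unramified $y$ we have $f_v(y) = 1$ if $v \notin S$, and
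  \begin{equation*}
    f_v(y) = \big(2 + \chi'(v)\big) \mathbf{1}_{y_v = 0} - 1 \qquad \text{if } v \in T.
  \end{equation*}
  Over $\QQ$ we also have $f_\infty = \kappa_\infty$, and \eqref{eq:euler} gives $f_3(0) = \kappa_3$ and $|f_3| \leq 9$.

  The term $y = 0$ is therefore twice the stated main term. Any other pair $\pm y$ that contributes corresponds to an extension $F$ as in the statement. For $v \in T$ with $v \nmid 3$, the factor $f_v(y)$ is then $2$, $-1$ or $0$ according as $v$ is split, inert or partially split in $F$. Its absolute value is $w_F(v)$.
\end{proof}

\section{The Mass Formula for Cubic Fields}\label{sec:mass}

In this section $K = \QQ$. Recall that $N(n)$ counts the impure cubic fields that ramify at exactly the primes dividing $n$, and that $\nu_2 = 4$, $\nu_3 = 8$ and $\nu_p = 2$ for $p \geq 5$.

\begin{theorem}\label{thm:mass}
  Let $\epsilon > 0$. For almost all squarefree $n$ we have
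  \begin{equation*}
    N(n) = \frac{1}{3} \prod_{p \mid n} \nu_p + O\big((\log n)^{2/3 + \epsilon}\big).
  \end{equation*}
\end{theorem}

We will sum Proposition~\ref{prop:count} over $\chi$, and we need one estimate for each of its two terms. For characters $\psi, \psi'$ modulo $24$ (all of which are real) and squarefree $n$ prime to $6$, put
\begin{equation}\label{eq:U}
  U(n; \psi, \psi') = \sum_{ab \mid n,\ a > 1,\ b > 1} \psi(a) \psi'(b) \leg{b}{a}.
\end{equation}
The proof of the first estimate adapts the method of linked variables of Heath-Brown \cite{heath-brown} and Fouvry--Kl\"uners \cite{fouvry-klueners}. It uses the bound of Friedlander and Iwaniec \cite[Lemma 2]{FI}: if $\alpha_k$ and $\beta_l$ are bounded by $1$ and supported on odd integers, then
\begin{equation}\label{eq:bilinear}
  \sum_{k \leq Q} \sum_{l \leq P} \alpha_k \beta_l \leg{l}{k} \ll PQ \big(P^{-1/6} + Q^{-1/6}\big) (\log 3PQ)^{7/6}.
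\end{equation}

\begin{lemma}\label{lem:U}
  We have $|U(n; \psi, \psi')| \leq (\log X)^{3/5}$ for all but $o(X)$ squarefree $n \leq X$ prime to $6$.
\end{lemma}

\begin{proof}
  Put $\eta = 1/100$ and $z = \exp((\log X)^{\eta})$. Let $\cN$ consist of the squarefree $n \leq X$ prime to $6$ that have at most $(1 + \eta) \log \log X$ prime factors, of which at most $2 \eta \log \log X$ are $\leq z$. By the Tur\'an--Kubilius inequality, these two conditions exclude $o(X)$ integers. Since $\log 3 + 7 \eta < 6/5$, it suffices to prove that
  \begin{equation}\label{eq:secondmoment}
    \sum_{n \in \cN} U(n; \psi, \psi')^2 \ll X (\log X)^{\log 3 + 7 \eta}.
  \end{equation}
  Expand the square as a sum over quadruples $(a, b, a', b')$. On the primes dividing $n$, consider the graph that joins each prime of $a$ to each prime of $b$, and the corresponding graph for $a'$ and $b'$. Let $\Delta$ be their symmetric difference. We call the quadruple \emph{degenerate} if all primes $p > z$ are isolated in $\Delta$.

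  {\bfseries Degenerate quadruples.} An isolated prime has the same neighbours in the two graphs. As $a, b, a', b' > 1$, either it divides none of these four numbers, or one of the following holds:
  \begin{enumerate}
    \item it divides $a$ and $a'$, and $b = b'$; or it divides $b$ and $b'$, and $a = a'$;
    \item it divides $a$ and $b'$, and $b = a'$; or it divides $b$ and $a'$, and $a = b'$.
  \end{enumerate}
  Cases (1) and (2) cannot both occur in one quadruple, since $a \neq b$ and $a' \neq b'$. Once the case is chosen, there are three ways to place each prime $p > z$, and at most nine ways to place each of the others. So each $n \in \cN$ has at most $2 \cdot 3^{\omega(n)} 9^{2 \eta \log \log X} \ll (\log X)^{\log 3 + 7 \eta}$ degenerate quadruples.

  {\bfseries The other quadruples.} Let $p > z$ be the largest prime that is not isolated, let $k > 1$ be the product of its neighbours in $\Delta$, and write $n = pr$. Fix $r$, the placement of its primes among $a, b, a', b'$, and the placement of $p$. For each $r$ there are at most $9^{\omega(n)} \leq (\log X)^3$ choices. They determine $k$ and the non-isolated primes of $r$. The prime $p$ then runs over the primes not dividing $r$ in a subinterval of $(z, X/r]$. By quadratic reciprocity the summand is a fixed sign times $\psi''(p) \leg{p}{k}$, for a fixed character $\psi''$ modulo $24$. Put
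  \begin{equation*}
    E(k, P) = \max_{\psi''} \max_{y \leq P} \bigg| \sum_{p \leq y} \psi''(p) \leg{p}{k} \bigg|.
  \end{equation*}
  Writing $r = jk$, we see that these quadruples contribute
  \begin{equation}\label{eq:nondeg}
    \ll (\log X)^3 \sum_{jk \leq X/z} \big( E(k, X/jk) + \log X \big).
  \end{equation}
  Here and below, $k > 1$ is squarefree and prime to $6$.

  We claim that $\sum_{k \leq Q} E(k, P) \ll PQ (\log X)^{-5}$ for $z \leq P \leq X$ and $Q \leq X$. If $Q \leq (\log X)^{100}$, this follows from the Siegel--Walfisz theorem, because $\log X \leq (\log P)^{1/\eta}$. For larger $Q$, we may restrict $y$ to the multiples of $P (\log X)^{-5}$ with an acceptable error. For each such $y$ and each $\psi''$ we apply \eqref{eq:bilinear}, with $\alpha_k$ the sign of the sum over $p$. The total is $\ll PQ (\log X)^{5 + 7/6 - 100/6}$, which proves the claim.

  Now split the sum in \eqref{eq:nondeg} into dyadic ranges $Q/2 < k \leq Q$, and use the claim with $P = 2X/jQ$. The sums over $j$ and $Q$ cost a factor $(\log X)^2$. Hence \eqref{eq:nondeg} is $O(X)$, and \eqref{eq:secondmoment} follows.
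\end{proof}

The second estimate reflects the fact that the mean value of $w_F(p)$ is $2/3$. We use two standard results. If $w$ is multiplicative and supported on squarefree integers, with $0 \leq w(p) \leq 2$, then by \cite[Theorem 2.14]{MV}
\begin{equation}\label{eq:multbound}
  \sum_{m \leq Z} w(m) \ll \frac{Z}{\log 2Z} \exp\bigg( \sum_{p \leq Z} \frac{w(p)}{p} \bigg).
\end{equation}
Next, prescribe an unramified splitting type at each prime dividing a squarefree integer $r$. By Taniguchi and Thorne \cite[Theorem 1.3]{TT}, the number of cubic fields $F$ with these types and with discriminant $|d_F| \leq Y$ is
\begin{equation}\label{eq:TT}
  \frac{Y}{3 \zeta(3)} \prod_{p \mid r} \delta_p + O(r Y^{5/6}).
\end{equation}
The density $\delta_p$ depends only on $p$ and its type. It is $1/6 + O(1/p)$ for split primes and $1/3 + O(1/p)$ for inert primes.

\begin{lemma}\label{lem:R}
  With $F$ running over the non-Galois cubic fields, we have
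  \begin{equation*}
    \sum_{|d_F| \leq X} \ \sum_{m \leq X/|d_F|} w_F(m) \ll_{\epsilon} X (\log X)^{2/3 + \epsilon}.
  \end{equation*}
\end{lemma}

\begin{proof}
  Consider the $O(Y)$ fields with $Y/2 < |d_F| \leq Y$, where $Y \leq 2X$ is a power of $2$, and put $Z = 2X/Y$. Let $\xi$ be the resolvent of $F$, and let $\lambda(p)$ be the $p$-th coefficient of $\zeta_F(s)/\zeta(s)$. Checking the splitting types gives
  \begin{equation}\label{eq:wbounds}
    w_F(p) \leq 1 + \xi(p), \qquad w_F(p) \leq \tfrac{2}{3} + \tfrac{2}{3} \xi(p) + \tfrac{1}{3} \lambda(p).
  \end{equation}
  Let $L(s)$ be $L(s, \xi)$ or $\zeta_F(s)/\zeta(s)$, with coefficients $a(p)$. For $y \geq 3$ we have
  \begin{equation}\label{eq:logL}
    \sum_{p \leq y} \frac{a(p)}{p} = \log L(1 + 1/\log y) + O(1).
  \end{equation}
  Since $L(\sigma, \xi) \ll \log Y$ for $\sigma > 1$, the first inequality in \eqref{eq:wbounds} and \eqref{eq:multbound} show that
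  \begin{equation}\label{eq:crude}
    \sum_{m \leq Z} w_F(m) \ll Z \log Y.
  \end{equation}
  The ranges with $\log Y \leq (\log X)^{1/3}$ therefore contribute $O(X (\log X)^{2/3})$ in total. Assume from now on that $Y$ is larger, and put $y_0 = (\log X)^3$ and $y_1 = Y^{1/100}$. We bound $\sum_{p \leq Z} (w_F(p) - 2/3)/p$ from above in three ranges.

  The primes $p \leq y_0$ contribute $O(\log \log \log X)$.

  For the primes $p > y_1$, note that both functions $L(s)$ are entire Hecke $L$-functions, of conductor at most $Y$ over $\QQ$. The Hadamard factorization \cite[Theorem 5.6]{IK} gives $-L'(\sigma)/L(\sigma) \leq C \log Y$ for $1 < \sigma \leq 2$, with $C$ absolute. Integrate this from $1 + 1/\log Z$ to $1 + 1/\log y_1$ and use \eqref{eq:logL}. We find that $\sum_{y_1 < p \leq Z} a(p)/p$ is bounded above by a constant. By \eqref{eq:wbounds}, so is the contribution of these primes.

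  For the remaining primes, let $e_p = 2/3 + O(1/p)$ be the mean of $w_F(p)$ with respect to the densities $\delta_p$. By \eqref{eq:TT}, the sum of $(w_F(p) - e_p)(w_F(p') - e_{p'})$ over all cubic fields with $|d_F| \leq Y$ is $O(p p' Y^{5/6})$ for $p \neq p'$. It is $O(Y)$ for $p = p'$. Hence
  \begin{equation*}
    \sum_{|d_F| \leq Y} \bigg( \sum_{y_0 < p \leq \min(y_1, Z)} \frac{w_F(p) - e_p}{p} \bigg)^2 \ll \frac{Y}{y_0} + y_1^2 Y^{5/6} \ll \frac{Y}{(\log X)^3}.
  \end{equation*}
  The inner sum thus exceeds $1$ for only $O(Y (\log X)^{-3})$ fields. By \eqref{eq:crude}, these fields contribute $O(X)$ after summing over $Y$.

  For all other fields, \eqref{eq:multbound} gives $\sum_{m \leq Z} w_F(m) \ll Z (\log 2Z)^{-1/3} (\log X)^{\epsilon}$. Summing over $F$ and $Y$, we obtain
  \begin{equation*}
    \ll X (\log X)^{\epsilon} \sum_{1 \leq i \ll \log X} i^{-1/3} \ll X (\log X)^{2/3 + \epsilon}. \qedhere
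  \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
  Let $\sqrt{X} < n \leq X$, and write $n = n_0 n'$ with $n_0 = \gcd(n, 6)$. After discarding $o(X)$ values, we may assume that $n'$ has a prime factor in every invertible class modulo $24$. The possible resolvents are $\chi = \chi_0 \leg{\cdot}{a}$, where $a \mid n'$, and where $\chi_0$ has conductor dividing $24$ and is unramified outside $n_0$.

  Suppose that $a = 1$. Then $\chi'$ is a character modulo $24$, which is non-trivial for impure fields. Some prime $p \mid n'$ has $\chi'(p) = -1$, and it would have to be totally ramified. By Lemma~\ref{lem:necessary} there are no such fields.

  For $a > 1$ we apply Proposition~\ref{prop:count}. At most three characters have $T = \emptyset$. A field $F$ in the error term satisfies $|d_F| \ll a$, the part of $|d_F|$ prime to $6$ is $a$, and its weight is $O(w_F(m))$ with $m = n'/a$. The pair $(F, m)$ determines $\chi$ and $n'$. By Lemma~\ref{lem:R}, the sum of all error terms over all $n \leq X$ is $O(X (\log X)^{2/3 + \epsilon/2})$. So for all but $o(X)$ values of $n$, the error terms add up to at most $(\log X)^{2/3 + \epsilon}$.

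  The main terms add up to
  \begin{equation}\label{eq:mainsum}
    \sum_{\chi_0} \ \sum_{a \mid n',\ a > 1} g(\chi_0, a) \sum_{b \mid n'/a} \chi_0 \chi_{-3}(b) \leg{b}{a}.
  \end{equation}
  Here $g(\chi_0, a)$ is $\kappa/2$, multiplied by $1 + \chi'(2)$ if $2 \in T$. The factors $\kappa_\infty$, $1 + \chi'(2)$ and $\kappa_3$ depend on $a$ only through $\leg{-1}{a}$, $\leg{2}{a}$ and $\leg{3}{a}$ respectively. These are independent characters modulo $24$. We may therefore expand $g(\chi_0, \cdot)$ in characters $\psi$ modulo $24$.

  The terms with $b > 1$ then form a bounded linear combination of sums $U(n'; \psi, \psi')$. By Lemma~\ref{lem:U} they contribute $O((\log X)^{3/5})$ for all but $o(X)$ values of $n$. For the terms with $b = 1$, note that $\sum_{a \mid n'} \psi(a)$ equals $2^{\omega(n')}$ if $\psi = 1$, and vanishes otherwise by our assumption on $n'$. So these terms contribute $\gamma \, 2^{\omega(n')} + O(1)$, where $\gamma$ is the sum over $\chi_0$ of the mean value of $g(\chi_0, \cdot)$.

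  It remains to compute $\gamma$. The mean of $\kappa_\infty/2$ is $1/3$. If $2 \mid n$, then each of the four choices for the $2$-part of $\chi_0$ gives a factor of mean $1$. If $3 \mid n$, then the two choices for the $3$-part give factors of mean $2$ and $6$. Hence $\gamma = \frac{1}{3} \prod_{p \mid n_0} \nu_p$, as required.
\end{proof}

By the Hardy--Ramanujan theorem, $2^{\omega(n)} \geq (\log n)^{0.69}$ for almost all $n$. We obtain the following.

\begin{corollary}
  For almost all squarefree $n$ we have $N(n) = \big( \frac{1}{3} + O((\log n)^{-1/50}) \big) \prod_{p \mid n} \nu_p$. In particular, almost every squarefree integer is the radical of the discriminant of an impure cubic field.
\end{corollary}

\begin{remark}
  Pure cubic fields always ramify at $3$. If $3 \mid n$ and $n > 3$, then $3 \cdot 2^{\omega(n) - 2}$ of them ramify at exactly the primes dividing $n$. As a check on the constants, summing the main term of Theorem~\ref{thm:mass} over all squarefree $n \leq X$ gives asymptotically
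  \begin{equation*}
    \frac{11}{10} \prod_p \Big(1 + \frac{2}{p}\Big) \Big(1 - \frac{1}{p}\Big)^2 \cdot X \log X.
  \end{equation*}
  This agrees with the count of impure fields in \cite[Theorem 2]{shankar-thorne}.
\end{remark}

\section{Cubic Function Fields}\label{sec:ff}

Now let $K = \FF_q(x)$, with $q$ fixed and prime to $6$. Let $N(S)$ be the number of impurely cubic extensions of $K$ with ramification locus $S$.

\begin{theorem}\label{thm:ff}
  Let $\epsilon > 0$. Among the sets $S$ of places of total degree $D$, the proportion that satisfy
  \begin{equation*}
    N(S) = 2^{|S| - 1} + O(D^{2/3 + \epsilon})
  \end{equation*}
  tends to $1$ as $D \to \infty$. In particular, $N(S) = (1 + o(1)) 2^{|S|-1}$ for a proportion of these sets tending to $1$.
\end{theorem}

\begin{proof}
  We treat the sets that contain $\infty$ and those that do not separately. The finite places of $S$ are given by a monic squarefree polynomial $n$, of degree $D - 1$ or $D$ respectively. Let $\eta = 1/100$. After discarding $o(q^D)$ polynomials, we may assume the following: $n$ has a prime factor of odd degree; $2^{\omega(n)} \geq D^{0.69}$ and $\omega(n) \leq (1 + \eta) \log D$; at most $2 \eta \log D$ prime factors have degree $\leq D^{\eta}$; and the other prime factors have distinct degrees. The last condition fails for a proportion $\ll \sum_{e > D^{\eta}} e^{-2}$, and the others follow from the Tur\'an--Kubilius inequality.

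  An impure extension with everywhere unramified resolvent has $\chi'(v) = (-1)^{\deg v}$. By Lemma~\ref{lem:necessary}, no such extension has ramification locus $S$. Every other resolvent ramifies at a non-empty subset $A \subset S$ of even degree. Each such $A$ carries two characters, which differ by $(-1)^{\deg}$. The main terms in Proposition~\ref{prop:count} therefore add up to
  \begin{equation*}
    \sum_{A, B} \leg{b}{a}.
  \end{equation*}
  Here $A \neq \emptyset$ and $B$ run over disjoint subsets of $S$ of even degree, and $a$ and $b$ are the monic polynomials given by their finite places. The terms with $B = \emptyset$ give $2^{|S| - 1} - 1$. The others form a bounded linear combination of the sums \eqref{eq:U}, with $\psi, \psi' \in \{1, (-1)^{\deg}\}$.

  We bound the second moment of these sums as in Lemma~\ref{lem:U}, with the condition $p > z$ replaced by $\deg p > D^{\eta}$. Each $n$ has $O(D^{\log 3 + 7 \eta})$ degenerate quadruples. In any other quadruple there is a unique non-isolated prime $p$ of largest degree $e > D^{\eta}$. Once $r = n/p$ and the placements are fixed, $p$ runs over all monic primes of degree $e$, or over none. The summand is a fixed sign times $\leg{p}{k}$, with $k$ squarefree and non-constant. By Weil's theorem the sum over $p$ is $O(D q^{e/2})$. These quadruples thus contribute $\ll D^4 \sum_{e > D^{\eta}} q^{D - e/2} \ll q^D$. Hence the sums \eqref{eq:U} are at most $D^{3/5}$ in absolute value for all but $o(q^D)$ sets $S$.

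  Finally we consider the error terms. The extensions $F$ that occur are simply ramified, with non-empty branch locus $A$. By Datskovsky and Wright \cite{DW}, the number of cubic extensions of $K$ with discriminant of degree at most $i$ is $O(q^i)$. Both $L(s, \chi')$ and $\zeta_F(s)/\zeta_K(s)$ are polynomials in $q^{-s}$ of degree $O(D)$. So \eqref{eq:wbounds} and Weil's theorem give
  \begin{equation*}
    \sum_{\deg v = e} w_F(v) \leq \frac{2 q^e}{3e} + O(D q^{e/2}).
  \end{equation*}
  We use this for $e > 10 \log D$, and $w_F \leq 2$ for smaller $e$. For $1 \leq j \leq D$, removing one place $v$ from a divisor $m$, with weight $\deg v$, yields
  \begin{equation*}
    j \sum_{\deg m = j} w_F(m) \ll q^j \prod_{\deg v \leq j} \big(1 + w_F(v) q^{-\deg v}\big) \ll q^j j^{2/3} D^{\epsilon/2}.
  \end{equation*}
  Summing over $F$ with $\deg A = D - j$ and then over $0 \leq j \leq D$, we find that the error terms for all $S$ add up to $O(q^D D^{2/3 + \epsilon/2})$. They are therefore at most $D^{2/3 + \epsilon}$ for all but $o(q^D)$ sets $S$.
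\end{proof}

\section{Multiplicative Recurrence}\label{sec:recurrence}

A set of integers of positive upper logarithmic density contains long divisibility chains, by the work of Behrend \cite{behrend} and of Davenport and Erd\H{o}s \cite{davenport-erdos}. We need a variant in which the quotient is made of primes satisfying splitting conditions that depend on the smaller integer. The proof combines the dilation property of logarithmic density with a variance computation of Tur\'an--Kubilius type.

\begin{lemma}\label{lem:recurrence}
  Let $Q$ be a positive multiple of $8$, and let $\cB$ be a set of squarefree integers of positive upper logarithmic density. Then there is a squarefree $m > 1$, all of whose prime factors are $1$ modulo $Q$, such that
  \begin{equation*}
    \Big\{ d \in \cB : dm \in \cB, \text{ and } \leg{d}{p} = 1 \text{ for all } p \mid m \Big\}
  \end{equation*}
  has positive upper logarithmic density.
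\end{lemma}

\begin{proof}
  Take a limit of logarithmic averages along a suitable ultrafilter, and normalize it. This gives a finitely additive probability measure $\mu$, defined on all sets of squarefree integers, with $\mu(\cB) > 0$. Sets of positive measure have positive upper logarithmic density. If $a$ is squarefree and prime to all elements of $\cE$, then
  \begin{equation}\label{eq:dilation}
    \mu(a \cE) = \mu(\cE)/a.
  \end{equation}
  On congruence classes $\mu$ is the natural density among squarefree integers. Hence the residues modulo $p^2$ for distinct primes $p$ are independent, and uniformly distributed over the non-zero classes.

  Fix $J$ with $(J + 1) \mu(\cB) > 2$, and let $\lambda$ be large. Choose finite sets of primes $P_1, \dots, P_J$ successively, such that $\lambda_j = \sum_{p \in P_j} 1/p \geq \lambda$, and such that every prime in $P_j$ is $1$ modulo $Q$ and modulo all primes in the earlier sets. Primes in different sets are then squares modulo one another.

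  For $\mathbf{p} = (p_1, \dots, p_J) \in \prod_j P_j$, let $\cD_{\mathbf{p}}$ be the set of squarefree $d$ with $\leg{d}{p_j} = 1$ for all $j$. For a set $\cE$ and $0 \leq k \leq J$, put
  \begin{equation*}
    \Phi_k(\cE) = \sum_{\mathbf{p}} \bigg( \prod_{j=1}^J \frac{2}{\lambda_j p_j} \bigg) \, \mu \big( \{ d \in \cD_{\mathbf{p}} : d p_1 \cdots p_k \in \cE \} \big).
  \end{equation*}
  Substitute $n = d p_1 \cdots p_k$. By \eqref{eq:dilation} and the choice of the sets $P_j$, we have
  \begin{equation*}
    \Phi_k(\cE) = \int_{\cE} X_1 \cdots X_k \, Y_{k+1} \cdots Y_J \, d\mu,
  \end{equation*}
  where
  \begin{equation*}
    X_j(n) = \frac{2}{\lambda_j} \, \# \Big\{ p \in P_j : p \mid n, \ \leg{n/p}{p} = 1 \Big\}, \qquad
    Y_j(n) = \frac{2}{\lambda_j} \sum_{p \in P_j,\ \leg{n}{p} = 1} \frac{1}{p}.
  \end{equation*}
  The conditions on $p$ in $X_j$ and $Y_j$ have probability $1/(2p + 2)$ and $p/(2p + 2)$ respectively. So both functions have mean $1 + O(1/\lambda)$ and variance $O(1/\lambda)$. Functions with different indices $j$ are independent. It follows that $\Phi_k(\cE) = \mu(\cE) + O_J(\lambda^{-1/2})$ for every $\cE$.

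  For large $\lambda$, the sum $\sum_{k=0}^J \Phi_k(\cB)$ therefore exceeds the value of $\Phi_0$ on the set of all squarefree integers. So for some $\mathbf{p}$, the measures of the $J + 1$ sets $\{ d \in \cD_{\mathbf{p}} : d p_1 \cdots p_k \in \cB \}$ add up to more than $\mu(\cD_{\mathbf{p}})$. Two of them, with indices $i < k$, meet in a set of positive measure. Multiplying this intersection by $p_1 \cdots p_i$ proves the lemma with $m = p_{i+1} \cdots p_k$.
\end{proof}

Iterating, as in the usual proof of Hilbert's cube lemma, gives the form that we will use.

\begin{corollary}\label{cor:cube}
  Let $Q$ and $\cB$ be as in Lemma \ref{lem:recurrence}, and let $s, J \geq 1$. Then there are pairwise coprime squarefree integers $m_1, \dots, m_s$ and a set $\cD$ of positive upper logarithmic density with the following properties.
  \begin{enumerate}
    \item Each $m_i$ has at least $J$ prime factors, all of which are $1$ modulo $Q$.
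    \item We have $\leg{d}{p} = 1$ for all $d \in \cD$ and all $p \mid m_1 \cdots m_s$.
    \item We have $d \prod_{i \in I} m_i \in \cB$ for all $d \in \cD$ and all subsets $I \subset \{1, \dots, s\}$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Apply the lemma $sJ$ times, each time to the set produced by the previous step, and let $\cD$ be the last set. By induction, the product of any $d \in \cD$ with any subset of the $sJ$ multipliers lies in $\cB$. These products are squarefree, so the multipliers are pairwise coprime. Group them into $s$ products of $J$ each.
\end{proof}

\section{Dihedral, Quartic and Other Solvable Fields}\label{sec:solvable}

We return to $K = \QQ$. For a homomorphism $\phi$ from $\Gamma_{\QQ}$ to a finite group, let $\ram(\phi)$ be the product of its ramified primes. We say that $\phi$ is \emph{split} at a set of primes $\Sigma$ if it is trivial on their decomposition groups.

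Let $\chi_2$ be the character of $\QQ(\sqrt{-1})$, let $\chi_p = \leg{\cdot}{p}$ for odd $p$, and put $\chi_n = \prod_{p \mid n} \chi_p$ for squarefree $n$. Then $\ram(\chi_n) = n$. By quadratic reciprocity,
\begin{equation}\label{eq:reciprocity}
  \chi_n(p) = \leg{n}{p} \qquad \text{for primes } p \equiv 1 \pmod 8.
\end{equation}
Let $\cN_{\Sigma}$ be the set of squarefree $n$ for which $\chi_n$ is split at $\Sigma$.

\begin{definition}
  A finite group $G$ is \emph{ubiquitous} if the following holds for every finite set of primes $\Sigma$. For all $n \in \cN_{\Sigma}$ outside a set of logarithmic density zero, there is a surjection $\phi : \Gamma_{\QQ} \to G$ that is split at $\Sigma$ and has $\ram(\phi) = n$.
\end{definition}

The case of interest is $\Sigma = \emptyset$; the other sets are needed for the induction. Recall that the \emph{semiabelian} groups are those obtained from the trivial group by repeatedly forming quotients and split extensions with finite abelian kernel.

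\begin{theorem}\label{thm:ubiq}
  \begin{enumerate}
    \item A semiabelian group whose centre has even order is ubiquitous.
    \item Let $H$ be ubiquitous, and let $A$ be a finite $H$-module. Suppose either that $A$ is semisimple, or that $|A|$ is odd and prime to the order of the image of $H$ in $\Aut(A)$. Then $A \rtimes H$ is ubiquitous.
  \end{enumerate}
\end{theorem}

We first set up the Selmer groups used in both parts. Let $\phi : \Gamma_{\QQ} \to H$ be surjective and split at $\Sigma$, and regard a finite $H$-module $A$ as a Galois module through $\phi$. Call a prime $p \notin \Sigma$ \emph{auxiliary} if $p \equiv 1 \pmod{|A|}$ and $\phi$ is split at $p$. For a product $m$ of distinct auxiliary primes, let $\Sel_m(A)$ consist of the classes in $H^1(\QQ, A)$ that vanish at $\Sigma$ and at $\infty$, and that are unramified at all primes not dividing $m$. Let $\Sel_m^*(A)$ be the dual group. Theorem~\ref{thm:GW} and \eqref{eq:euler} give
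\begin{equation}\label{eq:GWm}
  |\Sel_m(A)| = \theta(A) \, |A|^{\omega(m)} \, |\Sel_m^*(A)|, \qquad |A|^{-|\Sigma| - 2} \leq \theta(A) \leq |A|,
\end{equation}
with $\theta(A)$ independent of $m$. The primes dividing $\ram(\phi)$ contribute nothing to $\theta(A)$, because the unramified condition is imposed there. Restriction to inertia gives an exact sequence
\begin{equation}\label{eq:rho}
  0 \longrightarrow \Sel_1(A) \longrightarrow \Sel_m(A) \stackrel{\rho}{\longrightarrow} \bigoplus_{p \mid m} \Hom(I_p, A) \cong A^{\omega(m)}.
\end{equation}
A cocycle representing $c \in \Sel_m(A)$ defines a lift $\phi_c : \Gamma_{\QQ} \to A \rtimes H$ of $\phi$. This lift is split at $\Sigma$, and $\ram(\phi_c)$ is the product of $\ram(\phi)$ and the primes at which $\rho(c)$ is non-zero.

\begin{proof}[Proof of Theorem \ref{thm:ubiq}(1)]
  Fix $\Sigma$. We claim that for every semiabelian $G$ and every $\delta > 0$, there are finitely many surjections $\phi : \Gamma_{\QQ} \to G$, split at $\Sigma$ and ramified only at primes in $\cN_{\Sigma}$, such that the integers divisible by none of the numbers $\ram(\phi)$ have density less than $\delta$.

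  The claim holds for the trivial group and passes to quotients. Suppose that it holds for $H$, and let $\phi$ be one of the surjections onto $H$. Let $A$ be a finite $H$-module. Choose a finite Galois extension $E/\QQ$ that contains the field cut out by $\phi$, the roots of unity of order $4|A|$, and the square roots of the primes in $\Sigma$, and over which all classes in $\Sel_1^*(A)$ vanish. The primes that split completely in $E$ are auxiliary and lie in $\cN_{\Sigma}$.

  Let $m$ be a product of $|A|$ distinct such primes. Then $\Sel_m^*(A) = \Sel_1^*(A)$, so $\rho$ is onto by \eqref{eq:GWm}. Choose $c$ such that the components of $\rho(c)$ generate $A$. Then $\phi_c$ is surjective, and $\ram(\phi_c)$ divides $m \ram(\phi)$. The reciprocals of the primes that split in $E$ have divergent sum. So finitely many $m$ suffice to cover all multiples of $\ram(\phi)$ outside a set of arbitrarily small density. This proves the claim for $A \rtimes H$.

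  Now identify $\{\pm 1\}$ with a central subgroup of $G$. Let $n \in \cN_{\Sigma}$ be divisible by $r = \ram(\phi)$, with $\phi$ as in the claim. Then $n/r \in \cN_{\Sigma}$. The homomorphism $\phi \chi_{n/r}$ is split at $\Sigma$ and ramifies at exactly the primes dividing $n$. It agrees with $\phi$ on the inertia groups at the primes dividing $r$, and by Minkowski's theorem the images of these groups generate $G$. So it is surjective. Since $\delta$ was arbitrary, $G$ is ubiquitous.
\end{proof}

For part (2), note that $(A_1 \oplus A_2) \rtimes H = A_2 \rtimes (A_1 \rtimes H)$, and that the hypothesis is inherited by both steps. We may therefore assume that $A$ is indecomposable, and in particular an $\ell$-group for a prime $\ell$. If $\overline{H}$ has order prime to $\ell$, then $\ZZ_{\ell}[\overline{H}]$ is a product of matrix rings over unramified extensions of $\ZZ_{\ell}$. Its finite indecomposable modules are thus of the form $\Lambda/\ell^e \Lambda$, for a lattice $\Lambda$ with $\Lambda/\ell \Lambda$ simple. So in both cases of the theorem we are in the following situation, which we assume until its proof is complete:
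\begin{itemize}
  \item The module $V = A/\ell A$ is simple, and $\ell A$ is the unique maximal submodule of $A$.
  \item If $\ell A \neq 0$, then $\ell$ is odd and $H$ acts through a group of order prime to $\ell$.
\end{itemize}
Note that $|A[\ell]| = |V|$. Let $\pi : H^1(\QQ, A) \to H^1(\QQ, V)$ be the natural map, and put $C = |A|^{|\Sigma| + 3}$.

\begin{lemma}\label{lem:image}
  We have $|\pi(\Sel_m(A))| \geq |V|^{\omega(m)}/C$.
\end{lemma}

\begin{proof}
  If $\ell A = 0$, this follows from \eqref{eq:GWm}. Otherwise, taking invariants is exact for the action in question. So $H^1(\Gamma, \ell A) \to H^1(\Gamma, A)$ is injective for every closed subgroup $\Gamma$ of $\Gamma_{\QQ}$. Hence the kernel of $\pi$ on $\Sel_m(A)$ is $\Sel_m(\ell A)$.

  Multiplication by $\ell$ is a surjection $A \to \ell A$ that respects the local conditions. Its dual induces a map $\Sel_m^*(\ell A) \to \Sel_m^*(A)$, whose kernel has order at most $|V|$. Dividing \eqref{eq:GWm} for $A$ by \eqref{eq:GWm} for $\ell A$, we obtain
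  \begin{equation*}
    |\pi(\Sel_m(A))| \geq \frac{|A|^{-|\Sigma| - 2}}{|\ell A| \, |V|} \, |V|^{\omega(m)} = \frac{|V|^{\omega(m)}}{C}. \qedhere
  \end{equation*}
\end{proof}

The next proposition is the dichotomy described in the introduction. Its point is that $s$ and $J$ do not depend on $\phi$.

\begin{proposition}\label{prop:dichotomy}
  There are integers $s$ and $J$, depending only on $H$, $A$ and $|\Sigma|$, with the following property. Let $\phi : \Gamma_{\QQ} \to H$ be surjective and split at $\Sigma$. Let $m_1, \dots, m_s$ be pairwise coprime, each a product of at least $J$ distinct auxiliary primes. Then there are a subset $I \subset \{1, \dots, s\}$ and a surjection $\phi' : \Gamma_{\QQ} \to A \rtimes H$, split at $\Sigma$, such that
  \begin{equation*}
    \ram(\phi') = \ram(\phi) \prod_{i \in I} m_i.
  \end{equation*}
\end{proposition}

\begin{proof}
  Let $h = |H^1(H, V)|$, and let $W \subset H^1(\QQ, V)$ be the image of $H^1(H, V)$ under inflation. Put $s = Ch$, and choose $J$ with $|V|^J > C h \ell^s$.

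  We first note that $\phi_c$ is surjective whenever $\pi(c) \notin W$. Indeed, if its image is a proper subgroup, then it meets $A$ in a proper submodule, which lies in $\ell A$. The cocycle modulo $\ell A$ then vanishes on the kernel of $\phi$, so that $\pi(c) \in W$.

  {\bfseries Case 1: $\pi(\Sel_1(A)) \not\subset W$.} Take $I = \emptyset$ and $\phi' = \phi_c$, for any $c \in \Sel_1(A)$ with $\pi(c) \notin W$.

  {\bfseries Case 2: $\pi(\Sel_1(A)) \subset W$.} Put $m = m_1 \cdots m_s$, and let $R \cong \Sel_m(A)/\Sel_1(A)$ be the image of $\rho$ in \eqref{eq:rho}. Then $R$ maps onto $(\pi(\Sel_m(A)) + W)/W$, which is killed by $\ell$. By Lemma~\ref{lem:image},
  \begin{equation*}
    |R[\ell]| = |R/\ell R| \geq |V|^{\omega(m)}/s.
  \end{equation*}
  So $R[\ell]$ has index at most $s$ in $A[\ell]^{\omega(m)}$.

  The same lemma gives $|\pi(\Sel_{m_i}(A))| > h \ell^s$ for each $i$. We can therefore choose classes $c_i \in \Sel_{m_i}(A)$ successively, such that $\pi(c_1), \dots, \pi(c_s)$ are linearly independent over $\FF_{\ell}$ modulo $W$. Choose $y_i \in A[\ell]^{\omega(m)}$ whose component at $p$ is non-zero exactly when $p \mid m_i$ and $c_i$ is unramified at $p$.

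  Two of the $s + 1$ sums $y_1 + \dots + y_k$, for $0 \leq k \leq s$, are congruent modulo $R[\ell]$. So there are a non-empty interval $I$ and a class $c' \in \Sel_m(A)$ with $\rho(c') = \sum_{i \in I} y_i$. Put $c = \sum_{i \in I} c_i$. By construction, both $\rho(c + c')$ and $\rho(c - c')$ are non-zero at exactly the primes dividing $\prod_{i \in I} m_i$.

  It remains to see that $\pi(c + c')$ and $\pi(c - c')$ do not both lie in $W$. If $\ell A = 0$, then they are ramified at a prime where $\phi$ is unramified, so neither does. If $\ell A \neq 0$, then $\ell$ is odd, and their sum $2 \pi(c)$ does not lie in $W$. One of the two lifts $\phi_{c \pm c'}$ is therefore as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ubiq}(2)]
  Fix $\Sigma$. Let $\cB$ be the set of $n \in \cN_{\Sigma}$ that are not of the form $\ram(\phi')$ for a surjection $\phi' : \Gamma_{\QQ} \to A \rtimes H$ split at $\Sigma$. Suppose that $\cB$ has positive upper logarithmic density. Apply Corollary~\ref{cor:cube}, with $s$ and $J$ from Proposition~\ref{prop:dichotomy} and with $Q = 8 |A| \prod_{p \in \Sigma} p$. Let $\Sigma'$ be the set of primes dividing $m_1 \cdots m_s$.

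  By \eqref{eq:reciprocity}, the set $\cD$ is contained in $\cN_{\Sigma \cup \Sigma'}$. Since $H$ is ubiquitous, some $d \in \cD$ equals $\ram(\phi)$ for a surjection $\phi : \Gamma_{\QQ} \to H$ that is split at $\Sigma \cup \Sigma'$. The primes in $\Sigma'$ are auxiliary for $\phi$ and $\Sigma$. By Proposition~\ref{prop:dichotomy}, some product $d \prod_{i \in I} m_i$ does not lie in $\cB$. This contradicts Corollary~\ref{cor:cube}(3).
\end{proof}

\begin{corollary}\label{cor:examples}
  Let $G$ be one of the following groups:
  \begin{enumerate}
    \item a dihedral group;
    \item the symmetric group $S_4$;
    \item a solvable transitive group of prime degree and even order;
    \item the affine group $\FF_r \rtimes \FF_r^*$, for an odd prime power $r$.
  \end{enumerate}
  Then for every squarefree $n$ outside a set of logarithmic density zero, there is a Galois extension of $\QQ$ with group $G$ that ramifies at exactly the primes dividing $n$.
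\end{corollary}

\begin{proof}
  Cyclic groups of even order, and dihedral groups of order divisible by $4$, are ubiquitous by Theorem~\ref{thm:ubiq}(1). The other dihedral groups are $(\ZZ/k\ZZ) \rtimes \{\pm 1\}$ with $k$ odd, to which part (2) applies. The group $S_4$ is a split extension of $S_3$ by a simple module. Each group in (3) and (4) is either $\ZZ/2\ZZ$ or a split extension of a cyclic group of even order by a simple module. So all these groups are ubiquitous, and we take $\Sigma = \emptyset$.
\end{proof}

\begin{remark}
  The order of $G$ must be even for such a result to hold. At a ramified prime $p \equiv -1 \pmod{|G|}$, a generator of inertia is conjugate to its inverse. This is impossible in a group of odd order, and almost every integer has such a prime factor. Corollary~\ref{cor:examples}(3) therefore settles the question for all solvable groups of prime degree.
\end{remark}

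\begin{remark}\label{rem:limits}
  The proof of Theorem~\ref{thm:ubiq}(2) compares an integer with its multiples, which lie at different scales. This is why it gives logarithmic density. For $S_3$, natural density follows from Theorem~\ref{thm:mass}, which uses the Davenport--Heilbronn theorem. The hypothesis that the extension splits is used in Case 1 of Proposition~\ref{prop:dichotomy}: for a non-split extension, a large class group may obstruct the embedding problem without supplying a solution. We leave open the determination of all ubiquitous groups.
\end{remark}

\end{document}
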